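# CLEAR: Cluster Elimination with a Reserve for Maximal Matching in Sublogarithmic Distributed Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized distributed algorithm that, with high probability, finds a maximal matching of any $n$-vertex graph in $O(\log n/\log\log n)$ rounds of the LOCAL model. This answers the question of whether the $O(\log n)$ bound from 1986 can be improved asymptotically on general graphs. Our algorithm, *cluster elimination with a reserve* (CLEAR), groups vertices into clusters of varying radius and removes whole clusters from a vertex's neighborhood at once. A small random set of vertices is held back to serve those that fall behind. The analysis is self-contained and assumes nothing about degrees, girth or bipartiteness.

## 1 Introduction

Many coordination tasks in networks amount to pairing up neighbors until no two unpaired neighbors remain. The result is a maximal matching. One of the oldest questions in distributed computing is how many rounds of communication this takes.

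The algorithms of Israeli and Itai (1986), Luby (1986) and Alon et al. (1986) remove a constant fraction of the remaining edges per round in expectation, and finish in $O(\log n)$ rounds. Barenboim et al. (2016) obtained $O(\log\Delta+\mathrm{poly}\log\log n)$ rounds for maximum degree $\Delta$, which is no improvement when $\Delta$ is a power of $n$. The best lower bound in terms of $n$ is $\Omega(\sqrt{\log n})$ (Khoury and Schild, 2025), and the true complexity is listed as open by Khoury and Schild (2026, Problem 3). To our knowledge, no $o(\log n)$-round algorithm was known for general graphs.

Our aim is to provide one. We prove that $O(\log n/\log\log n)$ rounds suffice. This settles whether the logarithmic bound is optimal, although it does not close the gap to the lower bound.

The idea is that a vertex with very many neighbors must lie in a region where balls soon stop growing quickly. Its neighbors can then be grouped into comparatively few clusters, each small enough in radius to be managed by one center. We measure progress by the number of clusters in which a vertex still has an unmatched neighbor. That count is fragile, since one surviving neighbor keeps a whole cluster alive. We handle this with proposals whose rejection certifies that a cluster is exhausted, and with a reserve that absorbs the rare unlucky vertices.

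Section 2 defines the model and the clusters. Section 3 describes the algorithm, and Section 4 establishes its correctness and running time. Section 5 discusses earlier work and what remains open. The Supplementary Material contains a summary of the algorithm and all proofs.

## 2 Local Matching through Clusters

### 2.1 Setting and Notation

We work in the LOCAL model (Linial, 1992). The vertices of a graph $G$ have distinct identifiers and private random bits, and know an upper bound $n$ on their number. In each round a vertex may send a message of any size to each neighbor. We take $n$ to be large, and put

$$s=\ln n,\qquad X=\lfloor(\log_2 s)/100\rfloor,\qquad J=2^X .$$

Thus $s^{1/100}/2\le J\le s^{1/100}$. *With high probability* (w.h.p.) means with probability at least $1-n^{-c}$, for an arbitrary fixed $c$. Throughout, $c_1$ is a sufficiently large constant depending on $c$.

Edges are added to the matching and never removed. A vertex is **live** if it is unmatched, and an edge is live if both its ends are. Matched vertices keep relaying messages, so the distance $d$ is always that of $G$.

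A **$p$-sample** $T_p$ of a set $T$ contains each element independently with probability $p$. A random set $Z\subseteq T$ is **$p$-dominated** if $\mathbb E g(Z)\le \mathbb E g(T_p)$ for every increasing function $g$.

### 2.2 Clusters and Scales

Each vertex $z$ draws an independent exponential variable $E_z$ of mean 1. With $\beta=c_1s/\ln J$, the score of $z$ at $v$ is

$$\sigma_v(z)=E_z-\beta\ln\bigl(1+d(v,z)\bigr).$$

The **center** of $v$ is the highest-scoring $z$ among those with $1+d(v,z)<J$. The **scale** of $v$ is $i(v)=\lfloor\log_2(1+d(v,z))\rfloor\in\{0,\dots,X-1\}$.

**Definition 2.1 (Clusters and lists).** A *cluster* consists of all vertices with a given center and a given scale. A vertex $v$ *lists* a cluster if it is not $v$'s own, has scale at most $i(v)$, and contains a neighbor of $v$. A listed cluster is *live for $v$* if it contains a live neighbor of $v$.

**Lemma 2.2 (Short lists).** W.h.p., for every $i$, every vertex lists at most $\exp(3\beta2^{-i})$ clusters of scale $i$.

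A cluster of scale $i$ can collect messages from its neighbors, process them at its center, and announce the outcome in a **slot** of $\ell_i=2^{i+2}$ rounds. Slot length times the logarithm of the list bound is $O(\beta)=O(s/\log s)$ at every scale. This is the source of our gain.

Each cluster begins by computing a maximal matching of the subgraph it induces. After that, every live edge joins a vertex to a cluster that it lists. It remains to leave no live vertex with a live cluster.

### 2.3 Proposals

Let $K$ be a set of live vertices within one cluster, and let $P$ be a set of proposers outside it. The **greedy assignment with capacity $m$** processes $P$ in order of identifier. Each proposer is assigned to its first neighbor in $K$ that is not *full*, if there is one. A vertex is full once $m$ proposers have been assigned to it.

**Definition 2.3 (Blocking).** $P$ *blocks* $v$ in $K$ if all neighbors of $v$ in $K$ are full once the members of $P$ that precede $v$ have been processed.

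**Lemma 2.4 (Monotonicity).** If $P$ blocks $v$ in $K$, so does every superset of $P$.

In a **plain slot**, each proposer chooses one cluster, the capacity is 1, and all assigned pairs join the matching. No proposer is also available for assignment. Such a slot has two properties:

- If $v$ proposes to a cluster where it is not blocked, it is matched.
- If $v$ is blocked in a cluster, then all its available neighbors there are matched, whether or not $v$ proposed to it.

## 3 Shortening the Lists

The basic operation is a **pass**. Its inputs are two sets of live vertices, the proposers $T$ and the supply $S$, which may overlap. During a pass some vertices of $S$ are **frozen**, and do nothing until its last step. A listed cluster is **open** for $v$ if it contains a live, unfrozen neighbor of $v$ in $S$.

The clusters are divided into *classes*, which are the scales except in §3.5. Each class has a bound $D\ge\sqrt s$ on the number of its clusters that are open for any proposer. We put $x=\lfloor D^{1/5}\rfloor$. A class is **unfinished** for $v$ while more than $D/x$ of its clusters are open for $v$. A pass consists of the three steps in §§3.1–3.3.

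### 3.1 Setting Aside a Reserve

This step is run for each class in turn. Let $T'$ be the set of vertices of $T$ that are live and unfrozen at that moment. Each $v\in T'$ records the set $\Lambda(v)$ of its open clusters in the class.

**(R1)** In each cluster of the class, the live vertices of $S$ draw independent fair bits, which split them into two *groups*. Independently, the cluster freezes its first group with probability $1/x$, its second with probability $1/x$, and neither otherwise.

**(R2)** Each $v\in T'$ that is still unfrozen proposes to at most one group. It chooses each group of each cluster in $\Lambda(v)$ with probability $1/(2D)$. Each unfrozen group computes the greedy assignment with capacity $x$.

**(R3)** The proposers assigned to a full vertex are its *children*. If $T\cap S=\emptyset$, each full vertex is matched to one of its children.

Otherwise, direct arcs from children to parents and let $r=\lceil c_1s/\ln(x-1)\rceil$. A full vertex on a directed cycle of length at most $r$ discards its child on that cycle. Each full vertex then picks a uniformly random remaining child. On each component of picked arcs that is a path with fewer than $r$ arcs, consecutive vertices are matched in pairs, starting from the parent end.

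### 3.2 Thinning the Proposers

Here the classes are the scales, with $D_i=\exp(\lambda2^{-i})$ for some $\lambda\ge J^2$. All slots are plain. Only live, unfrozen vertices of $T$ propose, and only live, unfrozen vertices of $S$ are available.

In each slot of its own scale, a cluster either *receives* or *sends*. Its members are available only while it receives, and propose only while it sends.

**First part: equal scales.** All scales run in parallel, with scale $i$ using $\lceil10\ln D_i\rceil$ pairs of slots. For each pair, each cluster tosses a fair coin to decide in which slot it receives; it sends in the other.

At the start of the pair, $v$ notes its open clusters of scale $i(v)$ that will receive when its own cluster sends. In that slot, if still live, it proposes to a uniformly random noted cluster.

**Second part: lower scales.** A vertex may list clusters at many scales, and treating them one after another would be too slow. We therefore interleave them, in phases of widths

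$$W_1=X,\qquad W_{m+1}=\lceil3\log_2W_m\rceil .$$

The last phase is the first one of width at most 16. A phase of width $W$ lasts $\tau_W$ rounds, where $\tau_W$ is the least multiple of $4J$ that is at least $4A\lambda/\ln W$, and $A=2^{22}$. For each $i$, the phase is cut into $h_i=\tau_W/\ell_i$ slots. Clusters of scale $i$ receive in the odd slots and send in the even ones.

Let $j$ be the lowest unfinished scale of $v$ at the start of the phase. The **window** of $v$ consists of the scales $i<i(v)$ with $j\le i<j+W$. It is empty if no scale is unfinished.

For $i$ in the window, a receiving slot of scale $i$ is an **opportunity** for $v$ if it lies within a sending slot of $v$'s cluster, and not within a longer slot in which $v$ is proposing. When slots start together, longer ones are decided first.

At each opportunity, $v$ tosses a coin with heads probability $1/(32W)$. On heads it proposes to a uniformly random open cluster of scale $i$, if there is one. It has a *budget* of $\lfloor h_i/(8W)\rfloor$ proposals at scale $i$ per phase, and stops proposing at that scale once the budget is spent.

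After both parts, the **laggards** $L_i$ are the live, unfrozen proposers whose lowest unfinished scale is $i$.

### 3.3 Rescuing the Laggards

For each class, each of its laggards $v$ proposes to each frozen group of the clusters in $\Lambda(v)$, independently with probability $1/x$. Each frozen group computes the greedy assignment with capacity $x$.

Each member of the group draws a uniform number in $\{1,\dots,x\}$. It offers itself to the proposer assigned to it in that position, if there is one. A laggard with offers accepts one of them. The pass then ends, and all vertices are unfrozen.

### 3.4 Epochs

An **epoch** consists of two passes with the same $\lambda$. In the first, $T$ and $S$ are both the set of live vertices. Let $F$ be the set that this pass freezes. In the second, $T$ consists of the live vertices in $F$, and $S$ of the live vertices outside $F$.

We start with $\lambda=3\beta$. While $\lambda\ge J^2$, we run an epoch and replace $\lambda$ by $5\lambda/6$.

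### 3.5 Finishing

At this point each live vertex should have at most $N=\lceil Xe^{J^2}\rceil$ live clusters. From now on all clusters form one class, with slots of $2J$ rounds.

Each cluster draws $\lceil c_1s\rceil$ independent uniform labels from $\{1,\dots,2N\}$. A live vertex finds the first position at which its cluster's label differs from the labels of all its live clusters. Its *color* is that position together with that label, written in binary.

For each bit position and each bit value in turn, let $T$ be the live vertices whose color has that value there. Let $S$ be the other live vertices. Starting from $D=N$, proceed as follows.

**(F1)** While $D>\sqrt s$, run $\lceil c_1s/D^{1/6}\rceil$ passes with bound $D$, and then replace $D$ by $D^{5/6}$. In these passes, thinning consists of $\lceil5\ln D\rceil$ plain slots, in each of which every live proposer chooses a uniformly random open cluster. The laggards are the live proposers for which the class is still unfinished.

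**(F2)** Run $\lceil\sqrt s\rceil$ plain slots in which every live proposer chooses any open cluster.

## 4 Correctness and Running Time

The analysis rests on two facts. Thinning makes laggards rare, and a reserve can absorb any sufficiently rare set of laggards. We state the lemmas here and prove them in the Supplementary Material.

### 4.1 The Reserve

**Lemma 4.1 (Full vertices are matched).** Step (R3) takes $O(1+s/\ln x)$ rounds and w.h.p. matches every full vertex. If $T\cap S=\emptyset$, it takes $O(1)$ rounds and always does so.

**Lemma 4.2 (Rescue).** Fix a class with bound $D$, and condition on the history before its reserve step.

(a) Among any $D$ or fewer clusters of the class, fixed in advance, more than $4D/x$ freeze a group with probability at most $\frac12\exp(-D^{1/6})$.

(b) Let $L$ be the laggards of the class, and let $Z\subseteq T'$ be determined before the rescue. Suppose that $Z$ is $1/(8D)$-dominated, conditionally on the history through the reserve step. Then, for each $v$, the probability that (R3) matches every full vertex, $v\in L\subseteq Z$, and $v$ remains unmatched after the rescue is at most $\frac12\exp(-D^{1/6})$.

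Part (b) compares the frozen groups with the unfrozen ones. Steps (R2) and (R3) exhaust the neighborhoods that are in heavy demand. A laggard therefore has many lightly demanded groups, and a random share of those were frozen.

### 4.2 Thinning

Whether one proposer survives depends on the choices of many others. The next lemma lets us compare the survivors with an independent sample.

**Lemma 4.3 (One account per vertex).** Let $(M_v)_{v\in T}$ be nonnegative supermartingales on a common finite filtration, each starting at a value at most $p\le1$. Suppose that at each step only one of them can change, and that its index is known before the step. Then the set of $v$ whose final value is at least 1 is $p$-dominated.

**Lemma 4.4 (Laggards are rare).** The procedure of §3.2 takes $O(\lambda)$ rounds. For each $i$ there is a set $Z_i\subseteq T$ that is $1/(8D_i)$-dominated, conditionally on the history before thinning, such that w.h.p. $L_i\subseteq Z_i$.

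**Corollary 4.5 (One epoch).** Suppose that $\lambda\ge J^2$ and every live vertex has at most $D_i=\exp(\lambda2^{-i})$ live clusters of each scale $i$. An epoch takes $O(\lambda+Xs/J)$ rounds, and w.h.p. reduces these bounds to $D_i^{5/6}$.

### 4.3 The Main Result

**Lemma 4.6 (Finishing).** If every live vertex has at most $N$ live clusters, the procedure of §3.5 takes $O(J^6s^{11/12})$ rounds and w.h.p. leaves no live edge.

**Theorem 4.7 (Sublogarithmic maximal matching).** For every constant $c$, CLEAR runs in

$$O\!\left(\frac{\log n}{\log\log n}\right)$$

rounds of the LOCAL model on every graph with at most $n$ vertices. It outputs a maximal matching with probability at least $1-n^{-c}$.

## 5 Discussion

### 5.1 Related Work

The closest earlier result is that of Davies-Peck (2026), who computes $(2+\varepsilon)$-approximate matchings and vertex covers in $O(\log n/\log^2\log n)$ rounds. He generalizes the random-shift decomposition of Miller et al. (2013) in order to lower the effective degree of a graph. That idea is his, and our clusters are a variant of his decomposition. The order-statistics argument in Lemma 2.2 follows Miller et al. (2015). An approximation algorithm may leave some edges between unmatched vertices, whereas maximality allows none. The reserve and the interleaving of scales are our means of removing them all.

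Matching by proposals goes back to Hańćkowiak et al. (1998). Bar-Yehuda et al. (2017) observed that a random proposal either is likely to succeed or coincides with a large drop in degree. We use this dichotomy with clusters in place of neighbors. Giving lagging vertices enough slack to be matched with high probability is an idea of Barenboim et al. (2016). The coloring in §3.5 is a randomized form of the color reduction of Linial (1992).

On the side of lower bounds, Kuhn et al. (2016) proved $\Omega(\sqrt{\log n/\log\log n})$. Khoury and Schild (2025) raised this to $\Omega(\sqrt{\log n})$, and Balliu et al. (2026) extended it to regular two-colored graphs. For maximal independent set, Khoury and Schild (2026) proved $\Omega(\log n/\log\log n)$. Our upper bound for matching has the same order.

### 5.2 Conclusion

Maximal matching can be solved in sublogarithmic randomized time on every graph. Its complexity now lies between $\Omega(\sqrt{\log n})$ and $O(\log n/\log\log n)$, and we do not know where in this range it falls. CLEAR uses large messages and very large constants, so its interest is theoretical. It would be worth learning whether the same bound is possible with short messages, or for maximal independent set.

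---

# Supplementary Material

## A Summary of the Algorithm

1. Form the clusters, and compute a maximal matching inside each one (§2.2).
2. Set $\lambda=3\beta$. While $\lambda\ge J^2$, run two passes (§3.4) and multiply $\lambda$ by $5/6$. A pass sets aside reserves, thins the proposers, and rescues the laggards.
3. Color the live vertices, and eliminate the remaining live edges one bit of the color at a time (§3.5).

The schedule depends only on $n$ and $c$. A vertex that finds one of the assumed bounds violated stops proposing. The output is always a matching, so only maximality can fail.

## B Proofs

**Proof of Lemma 2.2.** W.h.p. all $E_z<c_1s=\beta\ln J$. Then any $z$ with $1+d(v,z)\ge J$ has negative score at $v$, while $\sigma_v(v)\ge0$. So every center maximizes the score over the whole connected component.

Let $v$ have center $y$. Let $u$ be a neighbor of $v$ with center $z$ and scale $i\le i(v)$. Both $1+d(u,z)$ and $1+d(v,y)$ are at least $2^i$. Increasing either distance by 1 therefore lowers the corresponding score by at most $\beta2^{-i}$. Hence

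$$\sigma_v(z)\ge\sigma_u(z)-\beta2^{-i}\ge\sigma_u(y)-\beta2^{-i}\ge\sigma_v(y)-\gamma,\qquad\gamma=2\beta2^{-i}.$$

It suffices to count the scores at $v$ that lie within $\gamma$ of the maximum. Condition on the value $t$ of the $(m+1)$-st largest score, and on which $m$ vertices score higher. By memorylessness, each of these exceeds $t+\gamma$ independently with probability at least $e^{-\gamma}$. If more than $m$ scores lie within $\gamma$ of the maximum, none of them exceeds $t+\gamma$. This has probability at most $(1-e^{-\gamma})^m$.

For $m=\lceil c_1se^{\gamma}\rceil$, the probability is at most $n^{-c_1}$. Since $\beta2^{-i}\ge\beta/J\gg\ln s$, we have $m\le\exp(3\beta2^{-i})$. A union bound over $v$ and $i$ completes the proof. ∎

**Proof of Lemma 2.4.** Run the assignment for $P$ and for $P'\supseteq P$ side by side. We claim that every member of $K$ always has at least as many assigned proposers in the second run.

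A proposer in $P'\setminus P$ preserves this. Suppose a proposer in $P$ is assigned to $u$ in the first run. Its neighbors before $u$ are full in both runs. So in the second run it is also assigned to $u$, unless $u$ is already full there. Either way the claim is preserved. ∎

**Proof of Lemma 4.1.** Each proposer has at most one parent. If $T\cap S=\emptyset$, no child is full, and the claim is immediate.

In general, each vertex lies on at most one directed cycle, so each full vertex keeps at least $x-1$ children. The picked arcs have in-degree and out-degree at most 1, and contain no cycle of length at most $r$.

At most one directed path with $r$ arcs starts from a given vertex. All its arcs are picked with probability at most $(x-1)^{-r}\le n^{-c_1}$. Thus w.h.p. all components are paths with fewer than $r$ arcs.

Every full vertex picks a child, so it lies on such a path and is not its child end. The pairing covers every vertex of the path except possibly that end. Everything can be computed in $O(r)$ rounds. ∎

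**Proof of Lemma 4.2.** In (a), the count is a sum of independent indicators with mean at most $2D/x$. Chernoff's bound gives probability at most $e^{-2D/(3x)}$, which suffices.

For (b), fix $v\in T'$, and let $K$ be a group of a cluster $C\in\Lambda(v)$. Blocking will refer to capacity $x$, and only to proposers $w\in T'$ with $C\in\Lambda(w)$. None of these lies in $C$.

Put $q=1/(4Dx)$. Call $K$ *heavy* if $T'_q$ blocks $v$ in $K$ with probability at least $2^{-8}$, and *light* otherwise. Given the earlier history, this depends only on the bits drawn inside $C$. We bound four bad events.

*(i) Some unfrozen heavy group fails to block $v$ in (R2).*

Condition on all clusters' freezing decisions and on the bits inside $C$. Each relevant proposer is unfrozen with probability at least $1/2$, independently of the others, because its cluster freezes at most one group. It then chooses $K$ with probability $1/(2D)$.

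The proposers to $K$ thus dominate a $1/(4D)$-sample, and hence the union of $x$ independent $q$-samples. By Lemma 2.4, a heavy group fails to block $v$ with probability at most $(1-2^{-8})^x$. Event (i) has probability at most $2De^{-x/256}$.

*(ii) At least $D/x$ clusters of $\Lambda(v)$ have a light group, but fewer than $D/(2x^2)$ light groups are frozen.*

Given all the bits, each such cluster independently freezes a light group with probability at least $1/x$. By Chernoff's bound, event (ii) has probability at most $e^{-D/(8x^2)}$.

*(iii) $Z$ crowds some light group.*

Here a set $Y$ *crowds* $K$ if a $1/x$-sample of $Y$ blocks $v$ in $K$ with probability greater than $1/2$. Crowding is increasing in $Y$. We may therefore bound its probability with $Y=T'_p$, where $p=1/(8D)$.

Split $Y$ into $x$ pieces by independent uniform labels. Given $Y$, each piece is a $1/x$-sample of $Y$. If $Y$ crowds $K$, the expected number of blocking pieces exceeds $x/2$. At least $x/4$ pieces then block with conditional probability at least $1/3$.

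On the other hand, the pieces can be coupled to lie inside $x$ independent $q$-samples of $T'$. Indeed $q=2p/x$, so a vertex belongs to at least one such sample with probability $1-(1-q)^x\ge p$. Choose uniformly one sample that contains it, and retain the vertex with the probability that makes the total exactly $p$.

As $K$ is light, at least $x/4$ pieces block with probability at most $2^x(2^{-8})^{x/4}=2^{-x}$. So $Y$ crowds $K$ with probability at most $3\cdot2^{-x}$, and event (iii) has probability at most $6D2^{-x}$.

*(iv) Events (i)–(iii) do not occur, (R3) matches every full vertex, and $v\in L\subseteq Z$, but $v$ receives no offer.*

In this situation, all neighbors of $v$ in unfrozen heavy groups were matched in (R3). As a laggard, $v$ still has more than $D/x$ open clusters, so each of them has a light group. Hence at least $D/(2x^2)$ light groups are frozen, and $L$ crowds none of them.

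Condition on the history before the rescue. These groups are untouched. In each of them:

- $v$ proposes with probability $1/x$;
- independently, $v$ is unblocked with probability at least $1/2$;
- once assigned, $v$ receives an offer with probability $1/x$.

Different groups use independent randomness. Event (iv) therefore has probability at most

$$\left(1-\frac1{2x^2}\right)^{D/(2x^2)}\le e^{-D/(4x^4)}\le e^{-x/4}.$$

Since $x=\lfloor D^{1/5}\rfloor$ and $D\ge\sqrt s$ is large, the four bounds sum to at most $\frac12\exp(-D^{1/6})$. ∎

**Proof of Lemma 4.3.** Let $g$ be increasing. For $y\in[0,1]^T$, let $\Gamma(y)$ be the expectation of $g$ on a random set that contains each $v$ independently with probability $y_v$. The function $\Gamma$ is affine and nondecreasing in each coordinate.

Each $y_v=\min(1,M_v)$ is a supermartingale, and only one predictable coordinate changes per step. Hence $\Gamma(y)$ is a supermartingale. Initially it is at most $\mathbb Eg(T_p)$. At the end it is at least $g(\{v:M_v\ge1\})$. ∎

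**Proof of Lemma 4.4.** Write $k_i=\ln D_i=\lambda2^{-i}$.

*Running time.* The first part takes $O(\max_i k_i\ell_i)=O(\lambda)$ rounds. In the second, the widths decrease at an iterated-logarithm rate, so $\sum_m1/\ln W_m=O(1)$. There are at most $X$ phases, and rounding their lengths adds $O(JX)=O(\lambda)$ rounds.

*Order of exposure.* Reveal the proposers' choices one at a time. Order the slots by starting time, with longer slots first in case of ties, and order each slot by identifier. Reveal the clusters' coins at the start of their pair.

The available members of a receiving cluster cannot be matched in any other way during its slot. So, just before $v$ chooses, it is already determined in which clusters of that slot $v$ is blocked.

We shall designate certain turns of $v$ as *chances*, using only the past. Suppose that each chance in a series matches $v$ with conditional probability at least $\alpha$. Then

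$$\mathbf 1\{\text{no chance in the series has succeeded}\}\,(1-\alpha)^{-\#\text{chances}}\tag{B.1}$$

is a supermartingale. It starts at 1 and changes only on $v$'s turns.

*First part.* Let $i=i(v)$. If scale $i$ is unfinished at the start of a pair, then $v$ has at least $D_i^{4/5}\ge e^{J}$ open clusters of that scale. It notes each independently with probability $1/2$. By Chernoff's bound, w.h.p. it notes at least a third of them, simultaneously for all such vertices and pairs. Assume this event.

Call a turn a chance if $v$ is unblocked in at least half of its noted clusters, so that $\alpha=1/2$. Any other turn closes at least a sixth of its open clusters, which can happen at most $6k_i$ times.

If $v$ stays live and scale $i$ stays unfinished, $v$ therefore has at least $4k_i$ chances. The corresponding process (B.1), which we call $M^0_v$, ends at no less than $2^{4k_i}\ge D_i^2$.

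*One phase of the second part.* Let the width be $W$, and let $i$ be in the window of $v$. Suppose that $v$ is live and scale $i$ is unfinished at the end of the phase.

Exactly $h_i/4$ receiving slots of scale $i$ lie within sending slots of $v$'s cluster. By the budgets, $v$ spends at most $\tau_W/8$ rounds proposing at higher scales. These rounds cover at most $h_i/8$ slots of scale $i$. So $v$ has at least $h_i/8$ opportunities at scale $i$.

Call an opportunity a chance if the budget is unspent and $v$ is unblocked in at least a $1/W$ fraction of its open clusters of scale $i$. Then $\alpha=1/(32W^2)$. Let $M^1$ be the process (B.1) for these chances. Counting the coins tossed at scale $i$ in this phase, also define the martingale

$$M^2=2^{\#\text{heads}}\left(1+\frac1{32W}\right)^{-\#\text{tosses}}.$$

There are two cases.

- *The budget is never spent.* Each opportunity that is not a chance divides the number of open clusters by at least $W$. There are at most $k_i/\ln W\le h_i/16$ of these. Thus $v$ has at least $h_i/16$ chances, and $M^1\ge\exp(h_i/(512W^2))$.
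- *The budget is spent.* There were at least $h_i/(8W)-1$ heads in at most $h_i$ tosses. Thus $2M^2\ge\exp(h_i/(20W))$.

Since $h_i\ge Ak_i/\ln W$, in both cases

$$M^1+2M^2\ge\exp\!\left(\frac{Ak_i}{512W^3}\right).\tag{B.2}$$

*Combining the phases.* Let $M_v$ be $M_v^0$ plus the sum of $M^1+2M^2$ over all phases and scales. Each summand stays constant outside its own phase, and stays at its initial value if its scale is not in the window. Then $M_v$ starts at a value at most $1+3X^2$ and changes only on $v$'s turns.

We claim that $v\in L_i$ implies $M_v\ge D_i^2$ at the end. If $i=i(v)$, this follows from the first part.

Otherwise, let $j_m$ be the lowest unfinished scale of $v$ at the start of phase $m$. The $j_m$ are nondecreasing and at most $i$. Take the largest $m$ with $i<j_m+W_m$, which exists because $W_1=X$.

- *Phase $m$ is the last phase.* Then $i$ is in its window and $W_m\le16$. As $A=1024\cdot16^3$, inequality (B.2) gives $M_v\ge e^{2k_i}$.
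- *Phase $m$ is not the last.* Put $j=j_{m+1}$. Then $j_m\le j\le i<j_m+W_m$, so $j$ is in the window of phase $m$ and is unfinished at its end. By the choice of $m$, we have $j\le i-W_{m+1}$. Hence $k_j\ge2^{W_{m+1}}k_i\ge W_m^3k_i$, and (B.2) at scale $j$ again gives $M_v\ge e^{2k_i}$.

Finally, put $Z_i=\{v:M_v\ge D_i^2\}$ and apply Lemma 4.3 to $M_v/D_i^2$. Its initial value is at most $(1+3X^2)/D_i^2\le1/(8D_i)$. ∎

**Proof of Corollary 4.5.** We have $\ln D_i\ge J$ for every $i$. Each reserve step therefore takes $O(J+s/J)=O(s/J)$ rounds, and the rescues take $O(JX)$ rounds in total. Together with Lemma 4.4, this gives the running time.

Also, $\exp(-D_i^{1/6})$ is smaller than every fixed negative power of $n$. Lemmas 4.1, 4.2(b) and 4.4, with $Z=Z_i\cap T'$, show that w.h.p. every laggard is matched. So a live proposer that was never frozen ends the pass with at most $D_i/x_i$ open clusters of scale $i$. By Lemma 4.2(a), w.h.p. at most $4D_i/x_i$ of any vertex's live clusters of scale $i$ freeze a group during the pass.

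After the first pass, a live vertex outside $F$ thus has at most $5D_i/x_i$ live clusters of scale $i$.

After the second, a live vertex in $F$ has at most $5D_i/x_i$ listed clusters of scale $i$ with a live neighbor outside $F$. It has at most $4D_i/x_i$ with a live neighbor in $F$. Finally, $9D_i/x_i\le D_i^{5/6}$. ∎

**Proof of Lemma 4.6.** Each position in the label sequence is suitable for a given vertex with probability at least $1/2$, independently. So w.h.p. every live vertex gets a color.

Let $uv$ be a live edge such that $v$ lists the cluster of $u$. If the two vertices choose the same position, their labels differ. Hence $u$ and $v$ have different colors, and $v\in T$, $u\in S$ for some bit position and value. Colors have $O(\log N+\log s)=O(J^2)$ bits.

It remains to show, for each choice of $T$ and $S$, that (F1) and (F2) leave no live proposer with an open cluster.

Consider one pass of (F1), with a valid bound $D$. Call a turn a chance if $v$ is unblocked in at least half of its open clusters. Every other turn at least halves their number. A laggard therefore has at least $5\ln D-\log_2D\ge3\ln D$ chances, and (B.1) ends at no less than $D^2$. By Lemma 4.3, the laggards are $D^{-2}$-dominated, and hence $1/(8D)$-dominated.

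Since $T\cap S=\emptyset$, no proposer is frozen and (R3) cannot fail. Apply Lemma 4.2 with $Z=L$. Except with conditional probability $\exp(-D^{1/6})$, a given proposer is either matched or left with at most $5D/x\le D^{5/6}$ listed clusters containing a live neighbor in $S$.

This count never increases. After $\lceil c_1s/D^{1/6}\rceil$ passes, the failure probability for each proposer is at most $n^{-c_1}$. So w.h.p. the bound $D$ remains valid throughout (F1).

Each slot of (F2) either matches a proposer or closes the cluster it chose. As at most $\sqrt s$ are open initially, none remains.

For the running time, a pass takes $O(J\ln N)=O(J^3)$ rounds. There are $O(\log J)$ values of $D$, with $O(s^{11/12})$ passes for each. Over the $O(J^2)$ choices of $T$ and $S$, the total is

$$O\!\left(J^2\bigl(J^3s^{11/12}\log J+J\sqrt s\bigr)\right)=O(J^6s^{11/12}).\qquad∎$$

**Proof of Theorem 4.7.** Forming the clusters and matching inside them takes $O(J)$ rounds. By Lemma 2.2, the hypothesis of Corollary 4.5 holds w.h.p. with $\lambda=3\beta$. Each epoch establishes that hypothesis for the next one.

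Once $\lambda<J^2$, every live vertex has at most $N$ live clusters, and Lemma 4.6 leaves no live edge. The argument uses polynomially many events, each of which fails with conditional probability $n^{-\Omega(c_1)}$ or less. For large enough $c_1$, all of them hold with probability at least $1-n^{-c}$.

There are $O(\log s)$ epochs, and their values of $\lambda$ decrease geometrically. The total number of rounds is

$$O(\beta)+O\!\left(\frac{Xs\log s}{J}\right)+O(J^6s^{11/12}).$$

The last two terms are $O(s^{0.99}\log^2s)$ and $O(s^{0.98})$. The first is $O(s/\log s)=O(\log n/\log\log n)$. ∎
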